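\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\wtH}{\widetilde H}
\newcommand{\wtK}{\widetilde K}
\newcommand{\wtR}{\widetilde R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fC}{\mathfrak C}
\newcommand{\oC}{\overline{\mathfrak C}}
\newcommand{\oG}{\overline\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
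\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\title{The nabla operator, Hall--Littlewood polynomials and tilting modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gu, Kang, Qiu, and Zhang proved the conjecture of Bergeron, Garsia, Haiman, and Tesler that the Schur coefficients of $\nabla\omega\wtH_\mu[X;0,t^{-1}]$ increase with $\mu$ in dominance order. We strengthen their theorem in two ways. First, we show that this function is the Frobenius characteristic of an explicit quotient of the diagonal coinvariant ring, so that the inequalities come from surjections of rings. Second, we construct a basis of symmetric functions on which $\nabla$ is Schur positive, and in which the dominance differences, the signed Hall--Littlewood polynomials and the signed Schur functions all expand positively. Both results extend to every positive power of $\nabla$. The main step is a decomposition into tilting modules, obtained from the tensor square of the Procesi bundle. It also proves the vanishing conjecture of Carlsson and Mellit that accounts for the sign of $\nabla s_\lambda$.
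\end{abstract}

\maketitle

\section{Introduction}
The nabla operator is tied to representation theory by a theorem of Haiman~\cite{Hai02}. Let $S=\C[\x,\y]$, where $\x=(x_1,\dots,x_n)$ and $\y=(y_1,\dots,y_n)$, and let $t$ and $q$ record the degrees in $\x$ and $\y$. The diagonal coinvariant ring $\DR_n$ is the quotient of $S$ by the ideal generated by the $\Sn$-invariants without constant term. Haiman proved that its Frobenius characteristic is $\nabla e_n$.

Bergeron, Garsia, Haiman, and Tesler~\cite{BGHT99} predicted that $\nabla$ is positive on several other families. Let $\iota(\lambda)=\sum_i\min(\lambda_i,i-1)$. Their Conjecture~I, the Schur positivity of $(-1)^{\iota(\lambda)}\nabla^rs_{\lambda'}$, was proved by Blasiak et al.~\cite{dens}. Their Conjecture~II, the Schur positivity of $(-1)^{n-\ell(\mu)}\nabla\wtH_\mu[X;0,t]$, is a consequence of the compositional shuffle theorem~\cite{HMZ12,CM18}. Their Conjecture~III is the case $r=1$ of the following theorem, whose two-column case is due to Qu~\cite{Qu26}.

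\begin{theorem}[Gu--Kang--Qiu--Zhang~\cite{GKQZ}]\label{thmold}
Let $r\geq1$, and let $\mu\unrhd\nu$ be partitions of $n$. Then $\nabla^r\omega\wtH_\mu[X;0,t^{-1}]$ and
\begin{equation}\label{eqdiff}
\nabla^r\omega\wtH_\mu[X;0,t^{-1}]-\nabla^r\omega\wtH_\nu[X;0,t^{-1}]
\end{equation}
are Schur positive, that is, their Schur coefficients lie in $\N[q,t]$.
\end{theorem}

The proof in~\cite{GKQZ} expands \eqref{eqdiff} in LLT polynomials and does not produce modules. Since $\mu=(n)$ gives $\nabla e_n$, one expects a family of quotients of $\DR_n$ behind the theorem; Bergeron, Descouens, and Zabrocki~\cite{BDZ10} studied a related filtration of the diagonal harmonic alternants. Our first result constructs such a family.

Let $K_\mu\subset\C[\x]$ be the span of the Specht polynomials of shape $\mu$ and all their partial derivatives. Let $J\subset S$ be the ideal generated by the alternating polynomials. With two more sets of variables $\mathbf u,\mathbf v$, put
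\begin{align*}
\mathcal V_r&=\{F\in J^{r-1}\otimes\C[\mathbf u,\mathbf v]:F(\x,\y,w\x,w\y)=0\text{ for all }w\in\Sn\},\\
\cI_\mu^{(r)}&=\operatorname{span}\{\,h(\partial_{\mathbf u})F|_{\mathbf u=\mathbf v=0}:h\in K_\mu,\ F\in\mathcal V_r\},\\
\DR_\mu^{(r)}&=\sgn^{r-1}\otimes J^{r-1}/\cI_\mu^{(r)}.
\end{align*}
Each $\cI_\mu^{(r)}$ is an $\Sn$-stable bihomogeneous ideal of $S$. If $\mu\unrhd\nu$, then $K_\mu\subseteq K_\nu$, and hence $\cI^{(r)}_\mu\subseteq\cI^{(r)}_\nu$.

\begin{theorem}\label{thmring}
For every $\mu\vdash n$ and every $r\geq1$,
\[
\Frob\DR_\mu^{(r)}=\nabla^r\omega\wtH_\mu[X;0,t^{-1}].
\]
Thus \eqref{eqdiff} is the Frobenius characteristic of the kernel of the surjection $\DR^{(r)}_\mu\to\DR^{(r)}_\nu$. For $r=1$ these are maps of rings, and $\DR^{(1)}_{(n)}=\DR_n$.
\end{theorem}

Our second result splits \eqref{eqdiff} into smaller positive pieces. Let $E=\C^n$. A subspace $W\subseteq E$ has \emph{type} $\nu\vdash n$ with respect to a matrix $A$ if
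\[
\dim(W+AW+\dots+A^{j-1}W)=\nu'_1+\dots+\nu'_j\qquad\text{for all }j\geq1.
\]
Let $A_\mu$ be nilpotent with Jordan blocks of sizes $\mu_1,\mu_2,\dots$, and let $U^k_\mu$ be the variety of $k$-dimensional subspaces $W$ with $W+A_\mu E=E$. Let $U_{\nu\mu}$ be the closure in $U_\mu^{\ell(\nu)}$ of the set of subspaces of type $\nu$ with respect to $A_\mu$. Using intersection cohomology, put
\[
Q_{\nu\mu}(t)=\sum_jt^{j/2}\dim IH^j(U_{\nu\mu}).
\]
We shall see that these are polynomials in $t$ and form a unitriangular matrix. So there is a basis $\{\Phi_\nu\}$ of the symmetric functions of degree $n$ such that
\begin{equation}\label{eqPhi}
\omega\wtH_\mu[X;0,t^{-1}]=\sum_{\nu\unlhd\mu}Q_{\nu\mu}(t)\,\Phi_\nu .
\end{equation}
Write $m_i(\mu)$ for the multiplicity of $i$ in $\mu$, and set $c(\mu)=n+2n(\mu)-\sum_i\binom{m_i(\mu)+1}{2}$, where $n(\mu)=\sum_i(i-1)\mu_i$.

\begin{theorem}\label{thmbasis}
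For every $\nu\vdash n$ and every $r\geq1$, the function $\nabla^r\Phi_\nu$ is Schur positive. Moreover:
\begin{enumerate}
\item if $\mu\unrhd\kappa$, then $Q_{\nu\mu}(t)-Q_{\nu\kappa}(t)\in\N[t]$;
\item $(-1)^{n-\ell(\mu)}\wtH_\mu[X;0,t]=\sum_{\nu:\,\ell(\nu)=\ell(\mu)}t^{c(\nu)}Q_{\nu\mu}(t^{-1})\,\Phi_\nu$, with coefficients in $\N[t]$;
\item $(-1)^{\iota(\lambda)}s_{\lambda'}$ is an $\N[t]$-linear combination of the $\Phi_\nu$.
\end{enumerate}
\end{theorem}

The positivity of $\nabla^r\Phi_\nu$ therefore contains Conjectures I, II and III at once. Parts (1) and (2) also show that Conjecture~II has a dominance refinement.

\begin{corollary}\label{corII}
If $\mu\unrhd\kappa$ and $\ell(\mu)=\ell(\kappa)$, then
$(-1)^{n-\ell(\mu)}\nabla^r\bigl(\wtH_\mu[X;0,t]-\wtH_\kappa[X;0,t]\bigr)$
is Schur positive for every $r\geq1$.
\end{corollary}

Finally, we lift Conjectures I and II to modules. Let $P$ be the Procesi bundle on the Hilbert scheme of $n$ points in the plane, and let $\Gamma_r=H^0(P(r-1)\otimes P)$. The algebra $S\rtimes\Sn$ acts through the second factor, and a commuting copy acts through the first. Let $R_\mu$ be the Garsia--Procesi ring, with $\y$ acting by zero, and let $V_\lambda$ be the Specht module.

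\begin{theorem}\label{thmtor}
Let $r\geq1$.
\begin{enumerate}
\item $V_\lambda$ occurs in $\Tor_i^S(\Gamma_r,\C)$ only for $i=\iota(\lambda)$. Its multiplicity space there has Frobenius characteristic $(-1)^{\iota(\lambda)}\nabla^rs_{\lambda'}$.
\item $\Tor^S_i(\Gamma_r,R_\mu\otimes\sgn)^{\Sn}$ is nonzero only for $i=n-\ell(\mu)$. It then has Frobenius characteristic $(-1)^{n-\ell(\mu)}\nabla^r\wtH_\mu[X;0,t]$.
\end{enumerate}
\end{theorem}

By Proposition~\ref{propident}, part (1) is Conjecture~A of Carlsson and Mellit~\cite{CM21}.

All three theorems follow from Theorem~\ref{thmtilt}, which writes $\Gamma_r/\y\Gamma_r$ as a direct sum of tilting modules $M_\nu$ for $\C[\x]\rtimes\Sn$. The multiplicity of $M_\nu$ turns out to be $\nabla^r\Phi_\nu$. The closest earlier work is~\cite{CM21}, where this quotient is realized as the homology of an open subset of an affine Springer fiber, stratified using open Hessenberg varieties. The link between these fibers and the Procesi bundle is due to Kivinen~\cite{Kiv20} and to Boixeda Alvarez and Losev~\cite{BL21}. We read the open condition as controllability of a linear system, which makes sense for every matrix, and we degenerate to nilpotent matrices, where Kato's theory~\cite{Kato17} applies. We use neither the shuffle theorem nor LLT polynomials. Gu et al.\ also prove Theorem~\ref{thmold} for all positive slopes in the Schiffmann algebra; our results concern the powers of $\nabla$ only.

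Section~\ref{secback} collects the results that we quote. Section~\ref{sectilt} proves vanishing theorems for tilting modules, and Section~\ref{seccontrol} constructs the modules $M_\nu$. Section~\ref{secaff} establishes the decomposition. In Section~\ref{secproofs} we deduce the theorems above and give examples.

\section{Background}\label{secback}
Our notation for symmetric functions follows~\cite{Mac95,Hai02}. In particular, $\wtH_\mu[X;q,t]$ is the modified Macdonald polynomial, and $\nabla\wtH_\mu=t^{n(\mu)}q^{n(\mu')}\wtH_\mu$. Homology means Borel--Moore homology with complex coefficients. Cohomology, ordinary or equivariant, is \emph{pure} if $H^j$ has weight $j$ for all $j$, and homology is pure if $H_j$ has weight $-j$. Weights are taken in the sense of mixed Hodge modules~\cite{Saito90}. A connecting homomorphism between pure groups is zero.

\subsection{Symmetric functions and modules}
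Let $\cA=\C[\x]\rtimes\Sn$. A \emph{module} is a finitely generated graded $\cA$-module. We give $H^j$ the degree $j/2$ and $H_j$ the degree $-j/2$, so half-integer degrees are allowed. We write $t^aM$ for a degree shift and $\dim_t$ for graded dimension. The variables act by zero on $V_\lambda$. Put
\[
\tor_i(M,N)=\Tor_i^{\C[\x]}(M,N)^{\Sn},\qquad (M,f)=\bigl\langle(\Frob M)[X(1-t)],\,\omega f\bigr\rangle .
\]
The groups $\tor_i$ are computed by the Koszul complex $(M\otimes N\otimes\bigwedge^\bullet\C^n)^{\Sn}$. Hence
\begin{equation}\label{eqeuler}
\sum_i(-1)^i\dim_t\tor_i(M,N)=(M,\omega\Frob N).
\end{equation}
If $M$ and $N$ are finite-dimensional, dualizing this complex gives, up to a shift,
\begin{equation}\label{eqdual}
\tor_i(M,N)^*\cong\tor_{n-i}(M^*,N^*\otimes\sgn).
\end{equation}
Let $b_\mu(t)=\prod_i\prod_{j=1}^{m_i(\mu)}(1-t^j)$. The orthogonality of Hall--Littlewood polynomials~\cite[III.4]{Mac95} reads
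\begin{equation}\label{eqorth}
\bigl\langle\wtH_\kappa[X(1-t);0,t],\,\omega\wtH_\mu[X;0,t]\bigr\rangle=\delta_{\kappa\mu}(-1)^{n-\ell(\mu)}t^{c(\mu)}b_\mu(t).
\end{equation}

\subsection{Springer fibers}\label{subspringer}
Let $G=\GL(E)$, with upper triangular subgroup $B$ and diagonal torus $T$. Let $\g\supset\fb\supset\fn$ be the Lie algebras of $G$, of $B$, and of the unipotent radical of $B$. Let $\cL$ and $\cL'$ be the direct images of the constant sheaf under $G\times_B\fn\to\g$ and $G\times_B\fb\to\g$. They agree on the nilpotent cone, which supports $\cL$. We have $\Ext_G^*(\cL,\cL)=\cA$, normalized so that $H_G^*(\g,\cL)$ is the natural module $\C[\x]$; see~\cite{CG97,Kato17}.

For an equivariant map $\varphi:\cY\to\g$, write $\cY_\fn=\varphi^{-1}(\fn)$ and $\cY_\fb=\varphi^{-1}(\fb)$. Up to a shift, $H_*^T(\cY_\fn)=H_G^*(\cY,\varphi^!\cL)$. So $\cA$ acts on this group, compatibly with proper pushforward, smooth pullback and long exact sequences for $G$-varieties over $\g$.

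Choose a grading $E=\bigoplus_{j\geq0}E_j$ with $A_\mu E_j=E_{j+1}$ for all $j\geq 0$, and let $\chi_\mu(\tau)$ act on $E_j$ by $\tau^j$. The graded automorphisms commuting with $A_\mu$ form a Levi factor $G_\mu\cong\prod_i\GL_{m_i(\mu)}$ of its centralizer. The ring $D_\mu=H^*_{G_\mu}(\mathrm{pt})$ is a polynomial ring in $\ell(\mu)$ variables, with $\dim_tD_\mu=1/b_\mu(t)$. The Springer fiber $\mathcal B_\mu$ of $A_\mu$ has an affine paving and dimension $n(\mu)$. It gives four modules
\[
R_\mu=H^*(\mathcal B_\mu),\quad K_\mu=H_*(\mathcal B_\mu)=R_\mu^*,\quad \wtR_\mu=H^*_{G_\mu}(\mathcal B_\mu),\quad\wtK_\mu=H_*^{G_\mu}(\mathcal B_\mu).
\]
The last two are free over $D_\mu$, whose action commutes with $\cA$. Modulo the augmentation ideal of $D_\mu$ they become the first two.

\begin{proposition}[\cite{DP81,GP92,BG92}]\label{propGP}
The ring $R_\mu$ is a quotient of $\C[\x]$, its only invariants are the constants, and $\Frob R_\mu=\wtH_\mu[X;0,t]$. Its dual is the space $K_\mu$ of the introduction, with $x_i$ acting as $\partial/\partial x_i$, and $K_\mu\subseteq K_\nu$ if $\mu\unrhd\nu$. Over $\C[x_1,\dots,x_{n-1}]\rtimes\mathfrak S_{n-1}$, each nonzero quotient $x_n^jR_\mu/x_n^{j+1}R_\mu$ is a shift of some $R_\rho$, where $\rho$ is $\mu$ with one box removed.
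\end{proposition}

\begin{theorem}[Kato~\cite{Kato17}]\label{thmkato}
We have $\Ext^i_\cA(\wtK_\kappa,R_\mu)=0$ unless $i=0$ and $\kappa=\mu$, and then this space is one-dimensional, of degree $2n(\mu)$. Up to a shift, $K_\mu$ is the largest graded quotient of $\C[\x]\otimes V_\mu$ whose constituents in positive degrees are all of the form $V_\lambda$ with $\lambda\rhd\mu$.
\end{theorem}

\subsection{The Procesi bundle}
Let $\fp_{ij}=(x_i-x_j,y_i-y_j)$. Haiman~\cite{Hai01} proved that $J^d=\bigcap_{i<j}\fp_{ij}^d$ and that $J^d$ is free over $\C[\y]$. He also proved that the blowup $\mathcal X$ of $J$ is normal, and finite and flat over the Hilbert scheme $\Hilb$. The Procesi bundle $P$ is the direct image of $\cO_{\mathcal X}$. We have $H^0(P(d))=\sgn^d\otimes J^d$, and $P^*(1)\cong P$ as vector bundles. Boixeda Alvarez and Losev~\cite[Section~3]{BL21} proved that $P^*\otimes P(r)\cong P(r-1)\otimes P$ has no higher cohomology for $r\geq1$.

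We call the action of $S\rtimes\Sn$ on $\Gamma_r$ through the first factor \emph{outer}; otherwise the action through the second factor is meant. Put $\oG_r=\Gamma_r/\y\Gamma_r$. Its component in each $\y$-degree is a module.

\begin{proposition}\label{propchar}
The sequence $\y$ is regular on $\Gamma_r$. If $X$ records the outer action and $Y$ the other action, then
\[
\Frob\oG_r=\nabla_X^r\,e_n\!\left[\frac{XY}{1-t}\right].
\]
Hence $\sum_i(-1)^i\Frob\tor_i(\oG_r,N)=\nabla^r\omega\Frob N$ for every finite-dimensional module $N$.
\end{proposition}

\begin{proof}
The sequence $\y$ is regular on $P$. So its Koszul complex on $P(r-1)\otimes P$ resolves a sheaf by bundles without higher cohomology, and it remains a resolution after taking sections. The localization formula of~\cite[Section~3]{Hai02} and the Cauchy identity for Macdonald polynomials give $\Frob\Gamma_r=\nabla_X^re_n[XY/((1-q)(1-t))]$; compare~\cite[Theorem~A]{CM21}. Passing to $\oG_r$ replaces $Y$ by $Y(1-q)$. The last claim follows from \eqref{eqeuler} and $\langle e_n[XY],f[Y]\rangle=(\omega f)[X]$.
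\end{proof}

\section{Tilting modules and Hall--Littlewood polynomials}\label{sectilt}
In this section, we show that the vanishing statements we need hold for every module with two kinds of filtration. The terminology comes from highest weight theory; for current algebras see Bennett and Chari~\cite{BC12}.

\begin{definition}
A module is \emph{tilting} if it has a finite filtration by shifts of the modules $\wtK_\mu$, and also a finite filtration by shifts of the modules $\wtR_\mu$.
\end{definition}

\subsection{Garsia--Procesi modules}
The powers of the augmentation ideal of $D_\mu$ filter $\wtR_\mu$ by shifts of $R_\mu$, and this filtration is finite in each degree. So if $\Ext^i_\cA(M,R_\mu)$ or $\tor_i(R_\mu,N)$ vanishes, the same holds with $\wtR_\mu$ in place of $R_\mu$. In particular, Theorem~\ref{thmkato} gives
\begin{equation}\label{eqext}
\Ext^{i}_\cA(\wtK_\kappa,\wtR_\mu)=0\quad(i>0),\qquad\dim_t\Hom_\cA(\wtK_\kappa,\wtR_\mu)=\delta_{\kappa\mu}\,t^{2n(\mu)}/b_\mu(t).
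\end{equation}
Since $\tor_i(M,K_\mu)$ is dual to $\Ext^i_\cA(M,R_\mu)$, it also gives
\begin{equation}\label{eqtorK}
\tor_i(\wtK_\kappa,K_\mu)=0\qquad\text{unless $i=0$ and $\kappa=\mu$.}
\end{equation}
Let $\operatorname{top}(M,N)$ be the largest $i$ with $\tor_i(M,N)\neq0$, or $-\infty$ if there is none.

\begin{lemma}\label{lemtop}
If $N$ is finite-dimensional, then $\operatorname{top}(K_\kappa,N)=\operatorname{top}(\wtK_\kappa,N)+\ell(\kappa)$.
\end{lemma}

\begin{proof}
Since $\wtK_\kappa$ is free over $D_\kappa$, there is a spectral sequence
\[
\Tor_a^{D_\kappa}\bigl(\tor_b(\wtK_\kappa,N),\C\bigr)\Longrightarrow\tor_{a+b}(K_\kappa,N),\qquad 0\leq a\leq\ell(\kappa).
\]
The term with $a=\ell(\kappa)$ and $b=\operatorname{top}(\wtK_\kappa,N)$ survives. It is the socle of a nonzero finite-dimensional graded $D_\kappa$-module, so it is nonzero.
\end{proof}

\begin{proposition}\label{proptilt}
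Let $M$ be a tilting module.
\begin{enumerate}
\item $M$ is generated over $\C[\x]$ by $M^{\Sn}$.
\item $\tor_i(M,K_\mu)=0$ for $i>0$, and $\tor_0(M,K_\mu)\to\tor_0(M,K_\nu)$ is onto if $\mu\unrhd\nu$.
\item $\tor_i(M,R_\mu\otimes\sgn)=0$ for $i\neq n-\ell(\mu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The ring $R_\kappa$ is a quotient of $\C[\x]$. By Nakayama's lemma, $\wtR_\kappa$ is generated over $\C[\x]$ by $D_\kappa$, which consists of invariants. The property passes to extensions.

(2) The vanishing follows from \eqref{eqtorK}. The cokernel of the map is $\tor_0(M,K_\nu/K_\mu)$. By (1), it is a quotient of a sum of copies of $(K_\nu/K_\mu)^{\Sn}=0$.

(3) By \eqref{eqdual}, \eqref{eqtorK} and Lemma~\ref{lemtop}, we have $\tor_i(R_\kappa,R_\mu\otimes\sgn)=0$ unless $\kappa=\mu$ and $i\geq n-\ell(\mu)$. The same then holds for $\wtR_\kappa$. The module $\wtR_\mu$ is finite over $\C[\x]$ and finite free over $D_\mu$. So it has depth $\ell(\mu)$, and its projective dimension over $\C[\x]$ is $n-\ell(\mu)$.
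\end{proof}

\subsection{Specht modules}
The next proof uses a standard straightening argument for line bundles on the Springer resolution, as in~\cite{Broer93,Bez03}.

\begin{lemma}\label{lemrows}
Let $\ell=\ell(\lambda)$. Then $\tor_i(\wtK_\kappa,V_\lambda)=0$ unless $\ell(\kappa)\leq\ell$ and $i\leq\binom\ell2$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the flag variety of $\GL_\ell$, and let $\mathcal N$ be the nilpotent cone of $\mathfrak{gl}_\ell$. For an equivariant coherent sheaf $\mathcal E$ on $T^*\mathcal B$, put
\[
F(\mathcal E)=\Hom_{\GL_\ell}\bigl((\C^\ell)^{\otimes n},R\Gamma(\mathcal E)\bigr).
\]
This is a complex of modules over the ring of equivariant $\C[\mathcal N]$-linear endomorphisms of $\C[\mathcal N]\otimes(\C^\ell)^{\otimes n}$. By the first fundamental theorem of invariant theory, this ring is a quotient of $\cA$, with $x_i$ acting as the tautological nilpotent matrix on the $i$th factor.

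For $\gamma\in\mathbb Z^\ell$ with sum $n$, let $\cO(\gamma)$ be the pullback to $T^*\mathcal B$ of the Borel--Weil line bundle $\cO_{\mathcal B}(\gamma)$, and put $F_\gamma=F(\cO(\gamma))$. Suppose that $\gamma$ is dominant. By Broer~\cite{Broer93}, $\cO(\gamma)$ has no higher cohomology, and its sections are generated over $\C[\mathcal N]$ by the irreducible representation of highest weight $\gamma$. The graded multiplicities in the space of sections are the Kostka--Foulkes polynomials of weight $\gamma$. Hence $F_\gamma=0$ if $\gamma_\ell<0$. If $\gamma_\ell\geq0$, then $F_\gamma$ is generated by $V_\gamma$ and has the character of $t^{n(\gamma)}K_\gamma$, so the two are isomorphic by Theorem~\ref{thmkato}.

Let $\mathcal D$ be the class of complexes $N$ such that $(\wtK_\kappa\otimes^L_{\C[\x]}N)^{\Sn}$ has no cohomology in negative degrees for any $\kappa$, and vanishes when $\ell(\kappa)>\ell$. It is closed under extensions and under the shift $[-1]$. By \eqref{eqtorK}, it contains $F_\gamma$ for dominant $\gamma$.

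We claim that it contains every $F_\gamma$. Suppose that $\gamma_j<\gamma_{j+1}$. Let $\alpha$ be the $j$th simple root, and let $\gamma^*$ be $\gamma$ with these two entries exchanged. Let $\Sigma\subset T^*\mathcal B$ be the divisor that is a $\mathbb P^1$-bundle over the cotangent bundle of the partial flag variety omitting the $j$th subspace. For every $\beta$ there is an exact sequence
\[
0\to\cO(\beta+\alpha)\to\cO(\beta)\to\cO_\Sigma(\beta)\to0 .
\]
If $\gamma_{j+1}=\gamma_j+1$, then $F(\cO_\Sigma(\gamma))=0$, so $F_\gamma\cong F_{\gamma^*}$. Otherwise, duality on the fibers $\mathbb P^1$ gives $F(\cO_\Sigma(\gamma))\cong F(\cO_\Sigma(\gamma^*-\alpha))[-1]$. Then $F_\gamma$ is an iterated extension of $F_{\gamma+\alpha}$, $F_{\gamma^*-\alpha}[-1]$ and $F_{\gamma^*}$. The claim follows by induction, first on $\sum_i\gamma_i^2$ and then on the number of pairs $i<i'$ with $\gamma_i<\gamma_{i'}$.

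Finally, $V_\lambda=F(\cO_{\mathcal B}(\lambda))$, where $\mathcal B$ is the zero section. The Koszul resolution of $\cO_{\mathcal B}(\lambda)$ has length $\binom\ell2$, and its terms are filtered by line bundles $\cO(\gamma)$. Hence $V_\lambda[-\binom\ell2]\in\mathcal D$.
\end{proof}

\begin{proposition}\label{propspecht}
If $M$ is tilting, then $\tor_i(M,V_\lambda)=0$ for $i\neq\iota(\lambda)$.
\end{proposition}

\begin{proof}
Let $d(\lambda)$ be the side of the Durfee square, so that $\iota(\lambda)+\iota(\lambda')+d(\lambda)=n$. We first show, by induction on $n$, that
\begin{equation}\label{eqbound}
\operatorname{top}(K_\kappa,V_\lambda)\leq\iota(\lambda)+\min(\ell(\kappa),d(\lambda)).
\end{equation}
Let $\ell=\ell(\lambda)$. If $\lambda_\ell\geq\ell$, then $\iota(\lambda)=\binom\ell2$ and $d(\lambda)=\ell$, and \eqref{eqbound} follows from Lemmas~\ref{lemtop} and~\ref{lemrows}.

If $\lambda_\ell<\ell$, remove the last box of the last row to obtain $\lambda^-$. Then $\iota(\lambda^-)=\iota(\lambda)-1$ and $d(\lambda^-)=d(\lambda)$. By the branching rule, $\tor_i(K_\kappa,V_\lambda)$ is a summand of $(\Tor_i^{\C[\x]}(K_\kappa,\C)\otimes V_{\lambda^-})^{\mathfrak S_{n-1}}$. By Proposition~\ref{propGP}, $K_\kappa$ is filtered by shifts of modules $K_\rho$ with $\ell(\rho)\leq\ell(\kappa)$, on which $x_n$ acts by zero. Such a layer contributes $\tor_i(K_\rho,V_{\lambda^-})\oplus\tor_{i-1}(K_\rho,V_{\lambda^-})$, computed in $n-1$ variables. This proves \eqref{eqbound}.

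Now \eqref{eqbound} and Lemma~\ref{lemtop} give $\tor_i(\wtK_\kappa,V_\lambda)=0$ for $i>\iota(\lambda)$. On the other hand, if $\tor_i(R_\kappa,V_\lambda)\neq0$, then \eqref{eqdual} and \eqref{eqbound} give $n-i\leq\iota(\lambda')+d(\lambda)$, that is, $i\geq\iota(\lambda)$. Hence $\tor_i(\wtR_\kappa,V_\lambda)=0$ for $i<\iota(\lambda)$. The two filtrations of $M$ finish the proof.
\end{proof}

\section{Controllable pairs and intersection cohomology}\label{seccontrol}
In this section, we construct an indecomposable tilting module $M_\nu$ for each $\nu\vdash n$, and we show that these modules are dual to the basis $\{\Phi_\nu\}$.

\subsection{Controllable pairs}
A pair $(A,W)$, with $A\in\g$ and $W\subseteq E$, is \emph{controllable} if no proper $A$-stable subspace contains $W$. Let $\fC_k$ be the variety of controllable pairs with $\dim W=k$. Controllability and the type of $W$ depend only on $W$ and on the map $\bar A:E\to E/W$ induced by $A$. Let $\oC_k$ be the variety of the resulting pairs $(\bar A,W)$. We have projections
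\[
\oC_k\xleftarrow{\ \pi\ }\fC_k\xrightarrow{\ \varphi\ }\g ,
\]
where $\pi$ is an affine bundle with fibers $A+\Hom(E,W)$, and $\varphi^{-1}(A_\mu)=U^k_\mu$.

By the classification of Kronecker and Brunovsk\'y~\cite{Bru70}, the $G$-orbits in $\oC_k$ are the sets $O_\kappa$ of pairs of type $\kappa$, where $\ell(\kappa)=k$. The orbit $O_\kappa$ contains $o_\kappa=(\bar A_\kappa,E_0)$. The stabilizer of $o_\kappa$ is isomorphic to the automorphism group of the bundle $\bigoplus_i\cO(-\kappa_i)$ on $\mathbb P^1$; compare~\cite{MH78}. It is connected, has Levi factor $G_\kappa$, and has dimension
\[
\sum_{i,j}\max(0,\kappa_i-\kappa_j+1)=kn+\binom k2-c(\kappa).
\]
Therefore $\dim O_\nu-\dim O_\kappa=c(\nu)-c(\kappa)$. Let $\IC_\nu$ be the intersection complex of the closure of $O_\nu$, normalized to be $\C$ in degree $0$ on $O_\nu$.

\begin{lemma}\label{lemsmooth}
The map $G\times\fC_k\to\oC_k\times\g$ sending $(g,A,W)$ to $(\pi(A,W),gAg^{-1})$ is smooth. Equivalently, the map of quotient stacks $\fC_k/G\to\oC_k/G\times\g/G$ is smooth.
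\end{lemma}

\begin{proof}
It suffices to show that $[\g,A]+\Hom(E,W)=\g$. A matrix orthogonal to the left side under the trace form commutes with $A$ and kills $W$. Its kernel is $A$-stable and contains $W$, so the matrix is zero.
\end{proof}

In particular, $G\times U^k_\mu\to\oC_k$ is smooth. So the pullback of $\IC_\nu$ to $U_\mu^k$ is the intersection complex of $U_{\nu\mu}$.

\begin{lemma}\label{lempure}
The cohomology $IH^*(U_{\nu\mu})$ is pure, and it vanishes unless $\nu\unlhd\mu$. If $\ell(\mu)=\ell(\nu)$, it is the stalk of $\IC_\nu$ at $o_\mu$. Thus $Q_{\nu\nu}=1$, and
\begin{equation}\label{eqdeg}
\deg Q_{\nu\mu}<\tfrac12\bigl(c(\nu)-c(\mu)\bigr)\qquad\text{if $\mu\neq\nu$ and $\ell(\mu)=\ell(\nu)$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $k=\ell(\nu)$ and $W\in U_\mu^k$. The space $W+\dots+A_\mu^{j-1}W$ maps onto $E/A_\mu^jE$, which has dimension $\mu_1'+\dots+\mu'_j$. So $W$ can have type $\nu$ only if $\nu\unlhd\mu$.

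The cocharacter $\chi_\mu$ rescales $A_\mu$, so it acts on $U_\mu^k$ and preserves $U_{\nu\mu}$. The limit of $\chi_\mu(\tau)W$ as $\tau\to0$ contains $E_0$, and so lies in $U_\mu^k$. The fixed points are the graded subspaces containing $E_0$, which form a projective variety. On an equivariant projective resolution of $U_{\nu\mu}$, limits therefore exist and the fixed locus is projective. By the Bia\l ynicki-Birula decomposition and Poincar\'e duality, the resolution has pure cohomology. The intersection cohomology is a direct summand of it.

If $\ell(\mu)=k$, then $U_\mu^k$ is an affine space contracted to the point $E_0$. So the cohomology equals the stalk, and \eqref{eqdeg} is the support condition for $\IC_\nu$.
\end{proof}

\subsection{The modules $M_\nu$}
For $\nu\vdash n$ with $\ell(\nu)=k$, define
\[
M_\nu=H^*_G(\fC_k,\ \pi^*\IC_\nu\otimes\varphi^*\cL).
\]

\begin{theorem}\label{thmM}
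The module $M_\nu$ is pure and tilting. The graded multiplicities in its two filtrations are
\[
[M_\nu:\wtK_\mu]=t^{2n(\mu)}Q_{\nu\mu}(t),\qquad
[M_\nu:\wtR_\kappa]=\begin{cases}t^{c(\nu)-c(\kappa)}Q_{\nu\kappa}(t^{-1})&\text{if }\ell(\kappa)=k,\\0&\text{otherwise.}\end{cases}
\]
Moreover, the restriction map $H^*_G(\fC_k,\pi^*\IC_\nu\otimes\varphi^*\cL')\to M_\nu$ is an isomorphism.
\end{theorem}

\begin{proof}
By Lemma~\ref{lemsmooth}, the complex defining $M_\nu$ is a smooth pullback of $\IC_\nu\boxtimes\cL$. So its $!$-restriction to the preimage of an orbit in either factor can be computed in that factor.

First stratify the support by the preimages of the nilpotent orbits. The orbit of $A_\mu$ has codimension $2n(\mu)$ in the nilpotent cone, so the $!$-restriction of $\cL$ to it has stalk $t^{2n(\mu)}K_\mu$. By Lemma~\ref{lempure}, $IH^*_{G_\mu}(U_{\nu\mu})$ is pure and free over $D_\mu$. By the K\"unneth formula, the cohomology with supports in this stratum is
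\[
IH^*_{G_\mu}(U_{\nu\mu})\otimes_{D_\mu}t^{2n(\mu)}\wtK_\mu\ \cong\ IH^*(U_{\nu\mu})\otimes t^{2n(\mu)}\wtK_\mu .
\]
These groups are pure, so all connecting maps vanish. This gives the purity of $M_\nu$ and the first filtration.

Next stratify by the sets $\pi^{-1}(O_\kappa)$. Let $C_\kappa$ be the stalk at $o_\kappa$ of the $!$-restriction of $\IC_\nu$ to $O_\kappa$. By Verdier duality and Lemma~\ref{lempure}, its cohomology is pure, of graded dimension $t^{c(\nu)-c(\kappa)}Q_{\nu\kappa}(t^{-1})$. The cohomology with supports in this stratum is
\[
H^*_{G_\kappa}\bigl(A_\kappa+\Hom(E,E_0),\ C_\kappa\otimes\cL\bigr).
\]
The action $A\mapsto\tau\chi_\kappa(\tau)^{-1}A\chi_\kappa(\tau)$ commutes with $G_\kappa$, preserves $\cL$, fixes $A_\kappa$, and has weight $j+1$ on $\Hom(E_j,E_0)$. So it contracts this affine space to $A_\kappa$, and the group is $H^*(C_\kappa)\otimes\wtR_\kappa$. Purity now gives the second filtration.

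The last computation applies equally to $\cL'$, and $\cL'\to\cL$ is an isomorphism at $A_\kappa$. The five lemma gives the final claim.
\end{proof}

\begin{corollary}\label{corM}
The module $M_\nu$ is indecomposable and $\N$-graded, with nonzero part of degree $0$. We have $Q_{\nu\mu}(t)=\dim_t\tor_0(M_\nu,K_\mu)\in\N[t]$. Every symmetric function $f$ of degree $n$ satisfies
\begin{equation}\label{eqexpand}
f=\sum_\nu(M_\nu,f)\,\Phi_\nu .
\end{equation}
\end{corollary}

\begin{proof}
By Theorem~\ref{thmM} and \eqref{eqext},
\[
\dim_t\Hom_\cA(M_\nu,M_\nu)=\sum_{\mu:\,\ell(\mu)=\ell(\nu)}\frac{t^{c(\nu)-c(\mu)}Q_{\nu\mu}(t^{-1})^2}{b_\mu(t)} .
\]
By \eqref{eqdeg}, the constant term is $1$, so $M_\nu$ is indecomposable. By the second filtration, its degrees are nonnegative and include $0$. The part of nonintegral degree is a direct summand, so it is zero.

Theorem~\ref{thmkato} and the first filtration give the formula for $Q_{\nu\mu}$. By \eqref{eqeuler}, it follows that $(M_\nu,\omega\wtH_\mu[X;0,t^{-1}])=Q_{\nu\mu}(t)$. Comparing with \eqref{eqPhi}, we see that \eqref{eqexpand} holds on a basis.
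\end{proof}

\section{Affine Springer fibers and the Procesi bundle}\label{secaff}
In this section, we fix $r\geq1$ and prove the following theorem.

\begin{theorem}\label{thmtilt}
In each $\y$-degree, $\oG_r$ is a finite direct sum of shifts of the modules $M_\nu$.
\end{theorem}

\subsection{The affine Springer fiber}
Let $\cF_m$ be the projective variety of complete chains of lattices $L=(L_0\supsetneq L_1\supsetneq\dots\supsetneq L_n=zL_0)$ such that $L_0\subseteq E[[z]]$ has colength $m$. Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $E$. A $T$-fixed chain has $L_0=\bigoplus_iz^{a_i}\C[[z]]\epsilon_i$, with $L_{j-1}/L_j$ spanned by a multiple of $\epsilon_{w(j)}$ for some $w\in\Sn$. We denote it by $\y^a[w]$. Localization embeds $\bigoplus_mH_*^T(\cF_m)$ in $\bigoplus_w\C(\x)[\y]\,[w]$, and $\sigma\in\Sn\subset G$ acts by $g[w]\mapsto\sigma(g)[\sigma w]$. The orbits of the Iwahori subgroup, which is the preimage of $B$ in $G(\C[[z]])$, are affine spaces. We call them \emph{cells}; each contains one fixed chain.

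Fix a diagonal matrix $\eta$ with distinct entries. Let $Z_m\subseteq\cF_m$ be the variety of chains preserved by $z^r\eta$, and let $Z=\bigsqcup_mZ_m$. Goresky, Kottwitz, and MacPherson~\cite{GKM06} proved that $Z$ meets each cell in an affine space. So $H_*^T(Z)$ is free over $\C[\x]$ and embeds in its localization. Multiplication by $y_j$ is induced by the translation $\epsilon_j\mapsto z\epsilon_j$.

We shall use the following fact about a variety with a $T$-stable affine paving. If a class belongs to the homology of a closed union of strata after tensoring with $\C(\x)$, then it belongs to that homology already. Indeed, the quotient is free over $\C[\x]$.

The next proposition is a version of results in~\cite{Kiv20,BL21,CM21}. We include a proof of the form that we need.

\begin{proposition}\label{propident}
Up to a shift of the $\x$-degree, $\Gamma_r\cong H_*^T(Z)$ as bigraded $S\rtimes\Sn$-modules.
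\end{proposition}

\begin{proof}
The space $\Gamma_r$ consists of the sections of $\cO(r-1)$ on $\mathcal X\times_{\Hilb}\mathcal X$. This scheme is flat over the second factor, and its components are the graphs of the permutations $w$. Restriction to the graphs embeds $\Gamma_r$ in $\bigoplus_wJ^{r-1}$. Since $\mathcal X$ is normal, the image is determined in codimension one. There the graphs meet only over the exceptional divisors, one for each $\fp_{ij}$. Near a general point of such a divisor, $\mathcal X\to\Hilb$ is a branched double cover with involution $(ij)$. So the graphs of $w$ and $(ij)w$ are glued transversally along it. The order of vanishing along the divisor is the $\fp_{ij}$-adic order. Hence
\begin{equation}\label{eqtuples}
\Gamma_r=\{(f_w)_{w\in\Sn}:\ f_w\in\fp_{ij}^{r-1}\text{ and }f_w-f_{(ij)w}\in\fp_{ij}^r\text{ for all $w$ and }i<j\},
\end{equation}
with $(\sigma f)_w=\sgn(\sigma)^{r-1}\sigma(f_{\sigma^{-1}w})$. Put $\Delta=\prod_{i<j}(x_i-x_j)$. The map
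\[
(f_w)\longmapsto\sum_w\sgn(w)\Delta^{-r}f_w\,[w]
\]
is injective and $S\rtimes\Sn$-linear. We show that its image is $H_*^T(Z)$.

Both spaces are the intersections of their localizations at the height one primes of $\C[\x]$. At a prime not containing $\Delta$, both are spanned by the fixed chains. At the prime $(x_i-x_j)$, only the conditions for the pair $i,j$ remain in \eqref{eqtuples}. The localization theorem replaces $Z$ by the fixed locus of the kernel of this root, which is a disjoint union of copies of the space $Z$ for $n=2$. So we may assume $n=2$.

Write $\alpha=x_1-x_2$, and write classes as pairs $(g_1,g_2)$. Put $\Pi_d=\alpha^{-d}\fp_{12}^d$. We must prove that
\begin{equation}\label{eqranktwo}
H_*^T(Z)=\{(g_1,g_2):\ g_1+g_2\in\Pi_r,\ \alpha g_1\in\Pi_{r-1}\}.
\end{equation}
Let $Z^{(d)}$ be the space of lattices $L_0\subseteq E[[z]]$ preserved by $z^d\eta$. The rank two computation of~\cite{GKM04,Kiv20}, restricted to these lattices by the fact above, gives $H_*^T(Z^{(d)})=\Pi_d$. The projection $Z\to Z^{(r)}$ is proper and surjective. By purity, it induces a surjection on homology, namely $(g_1,g_2)\mapsto g_1+g_2$. The preimage $Z'$ of $Z^{(r-1)}$ is a $\mathbb P^1$-bundle over it. Pulling back, we see that $(g/\alpha,-g/\alpha)\in H_*^T(Z)$ for all $g\in\Pi_{r-1}$. So it suffices to prove the inclusion $\subseteq$ in \eqref{eqranktwo}.

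The operator $z^r\eta$ gives an invariant section of the line bundle $\Hom(L_0/L_1,L_1/L_2)$ on $Z$, with zero set $Z'$. The cap product of $(g_1,g_2)$ with its Chern class is $\pm(\alpha g_1,-\alpha g_2)$, and therefore comes from $Z'$. Pushing forward gives $\alpha(g_1-g_2)\in\Pi_{r-1}$. Also $\alpha(g_1+g_2)\in\alpha\Pi_r\subseteq\Pi_{r-1}$. Hence $\alpha g_1\in\Pi_{r-1}$.
\end{proof}

\subsection{Degeneration to nilpotent matrices}
We now let $\eta$ vary, as in the variety of triples of Braverman, Finkelberg, and Nakajima~\cite{BFN18}. Fix $m$, put $\widehat\g=\g[z]/z^{m+1}$, and define
\[
\cY=\{(A(z),L)\in\widehat\g\times\cF_m:\ z^rA(z)L_j\subseteq L_j\text{ for all }j\}.
\]
This is well defined because $z^{m+1}E[[z]]\subseteq L_n$. We map $\cY$ to $\g$ by taking $A(0)$. Let $W(L)$ be the image of $L_0$ in $E=E[[z]]/zE[[z]]$. Let $\cY^\circ\subseteq\cY$ be the open set on which $(A(0),W(L))$ is controllable.

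Put $\widehat\fb=\fb+z\widehat\g$. The inclusions of $\fn+z\widehat\g$ and of the point $\eta$ in $\widehat\fb$ are $T$-equivariant. They give refined Gysin maps
\begin{equation}\label{eqgysin}
H_*^T(\cY_\fn)\longleftarrow H_*^T(\cY_\fb)\longrightarrow H_*^T(Z_m).
\end{equation}

\begin{lemma}\label{lemgysin}
Both maps in \eqref{eqgysin} are isomorphisms, and the resulting identification $H_*^T(\cY_\fn)\cong H_*^T(Z_m)$ is $\cA$-linear.
\end{lemma}

\begin{proof}
Over a cell, $\cY_\fb$ is a vector bundle, homogeneous under the Iwahori subgroup. Its fiber at the fixed chain contains the space $\widehat{\mathfrak t}$ of diagonal matrices in $\widehat\g$. So $\cY_\fn$ is a subbundle of corank $n$ over the cell.

The projection from the first bundle to $\widehat\fb$ is a submersion at each point $(\eta,L)$. Indeed, the image of the differential contains $[\widehat\fb,\eta]$, which is the off-diagonal part of $\widehat\fb$. It also contains $g\widehat{\mathfrak t}g^{-1}$ for some $g$ in the Iwahori subgroup. The diagonal projection maps $g\widehat{\mathfrak t}g^{-1}$ onto $\widehat{\mathfrak t}$, because it does so modulo $z$.

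Thus, over each cell, all three varieties are affine spaces, and the Gysin maps send fundamental classes to fundamental classes. So both maps are isomorphisms. They commute with pushforward to $H_*^T(\cF_m)$, in which $H_*^T(Z_m)$ embeds. For $\cY_\fn$ this pushforward is $\cA$-linear, since it comes from the closed embedding $\cY\subseteq\widehat\g\times\cF_m$. The action of $\cA$ on the target $H_*^T(\cF_m)=\C[\x]\otimes_{\C[\x]^{\Sn}}H_*^G(\cF_m)$ is the natural one.
\end{proof}

\begin{lemma}\label{lemopen}
The module $H_*^T(\cY^\circ_\fn)$ is pure and is a direct sum of shifts of the $M_\nu$. The Gysin map $H_*^T(\cY_\fb^\circ)\to H_*^T(\cY^\circ_\fn)$ is an isomorphism.
\end{lemma}

\begin{proof}
We use the Hessenberg paving of~\cite{GKM06}. Let $\Theta$ be a $G(\C[[z]])$-orbit in $\cF_m$. Its quotient $\overline\Theta$ by the first congruence subgroup is a flag variety of $G$, and $\Theta\to\overline\Theta$ is an affine bundle. For $L\in\Theta$, let $\mathfrak h_L=\{A(0):(A(z),L)\in\cY\}$. The spaces $\mathfrak h_L$ and $W(L)$ depend only on the image of $L$ in $\overline\Theta$, and they form vector bundles there. Put $k=\dim W(L)$. The part $\cY^\circ_\Theta$ of $\cY^\circ$ over $\Theta$ is an iterated affine bundle over
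\[
\mathcal H=\{(A,L)\in\g\times\overline\Theta:\ A\in\mathfrak h_L,\ (A,W(L))\text{ controllable}\}.
\]

The key point is that $\Hom(E,W(L))\subseteq\mathfrak h_L$. Indeed, a linear map $E\to W(L)$ lifts to a map $A(z):E[[z]]\to L_0$, and $z^rA(z)$ has image in $zL_0=L_n$ because $r\geq1$. Hence $\mathcal H=\overline{\mathcal H}\times_{\oC_k}\fC_k$, where $\overline{\mathcal H}$ is the controllable locus in the vector bundle with fibers $\mathfrak h_L/\Hom(E,W(L))$. The variety $\overline{\mathcal H}$ is smooth and closed in $\oC_k\times\overline\Theta$, so the map $\zeta:\overline{\mathcal H}\to\oC_k$ is projective.

By Lemma~\ref{lemsmooth}, the map $\mathcal H\to\g$ is smooth. Therefore, up to a shift,
\[
H_*^T\bigl((\cY^\circ_\Theta)_\fn\bigr)\cong H_G^*(\fC_k,\ \pi^*\zeta_*\C\otimes\varphi^*\cL).
\]
The same holds with $\fb$ and $\cL'$, and the Gysin map becomes the restriction map. The stabilizers in $\oC_k$ are connected, so the decomposition theorem writes $\zeta_*\C$ as a sum of shifts of the $\IC_\nu$. Theorem~\ref{thmM} now proves all the assertions for $\cY^\circ_\Theta$.

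There are finitely many orbits $\Theta$, and the five lemma gives the assertion on the Gysin map. By purity, $H_*^T(\cY^\circ_\fn)$ is pure and is an iterated extension of the contributions of the orbits. These extensions split, since $\Ext^1_\cA(M_\nu,M_\kappa)=0$ by \eqref{eqext}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmtilt}]
By Proposition~\ref{propident} and Lemma~\ref{lemgysin}, the part of $\Gamma_r$ of $\y$-degree $m$ is $H_*^T(\cY_\fn)$. By Lemma~\ref{lemopen}, it suffices to show that the restriction map
\[
\operatorname{res}:H_*^T(\cY_\fn)\to H_*^T(\cY_\fn^\circ)
\]
is onto, and that its kernel is the part of $\y\Gamma_r$ of degree $m$.

The group $H_j^T(\cY_\fn^\circ)$ has weight $-j$, while $H_{j-1}^T(\cY_\fn\setminus\cY_\fn^\circ)$ has weights at least $1-j$. So the connecting map vanishes, and $\operatorname{res}$ is onto.

Let $E'$ be the span of $\epsilon_1,\dots,\epsilon_{n-1}$. The chains with $W(L)\subseteq E'$ form a closed union of cells, whose fixed chains are those with $a_n\geq1$. So every class in $y_n\Gamma_r$ comes from the part of $\cY_\fn$ over these chains. Since $\fn$ preserves $E'$, this part does not meet $\cY^\circ$. Hence $\operatorname{res}$ kills $y_n\Gamma_r$. By $\Sn$-equivariance, it kills $\y\Gamma_r$.

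Conversely, let $\operatorname{res}(\xi)=0$. By the last assertion of Lemma~\ref{lemopen}, the lift of $\xi$ to $H_*^T(\cY_\fb)$ vanishes on $\cY_\fb^\circ$. So its image in $H_*^T(Z_m)$ vanishes on the locus where $(\eta,W(L))$ is controllable. The complement of this locus consists of the chains with $W(L)$ in a coordinate hyperplane, so it is $\bigcup_jy_jZ_{m-1}$. Since $H_*^T(Z_m)$ is pure, $\xi$ comes from the lowest weight part of the homology of this union. That part is the sum of the images of the groups $H_*^T(y_jZ_{m-1})$. Hence $\xi\in\y\Gamma_r$.
\end{proof}

\section{Proofs of the main theorems}\label{secproofs}
In this section, we apply the results of Section~\ref{sectilt} to $\oG_r$. It is tilting in each $\y$-degree by Theorems~\ref{thmM} and~\ref{thmtilt}.

\subsection{Proof of Theorem~\ref{thmring}}
We have $\Frob K_\mu=\wtH_\mu[X;0,t^{-1}]$. So Propositions~\ref{propchar} and~\ref{proptilt}(2) give
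\[
\Frob\tor_0(\oG_r,K_\mu)=\nabla^r\omega\wtH_\mu[X;0,t^{-1}].
\]
It remains to identify this space. In this proof only, write $\x,\y$ for the outer variables and $\mathbf u,\mathbf v$ for those of the second factor. The invariants of the second copy of $\Sn$ in $\Gamma_r$ are $H^0(P(r-1))=\sgn^{r-1}\otimes J^{r-1}$. By Proposition~\ref{proptilt}(1) and Nakayama's lemma, they generate $\Gamma_r$ over $\C[\mathbf u,\mathbf v]$. A section is zero exactly when it vanishes on the graph of every permutation. Leaving out the outer sign twist, we obtain an exact sequence
\[
0\to\mathcal V_r\to J^{r-1}\otimes\C[\mathbf u,\mathbf v]\to\Gamma_r\to0 .
\]
Tensor it over $\C[\mathbf u,\mathbf v]$ with $K_\mu$, on which $\mathbf v$ acts by zero, and project to the invariants of the second copy of $\Sn$. The last term becomes $\tor_0(\oG_r,K_\mu)$. The middle term becomes $J^{r-1}$, since the projection $K_\mu\to K_\mu^{\Sn}=\C$ takes the constant term. For $F=\sum_if_i\otimes g_i\in\mathcal V_r$ and $h\in K_\mu$, the image of $F\otimes h$ in $J^{r-1}$ is
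\[
\sum_if_i\cdot\bigl(g_i(\partial,0)h\bigr)(0)=h(\partial_{\mathbf u})F|_{\mathbf u=\mathbf v=0}.
\]
Hence $\tor_0(\oG_r,K_\mu)\cong\DR_\mu^{(r)}$.

Finally, let $f\in S$ be an invariant without constant term. Taking $F=f(\x,\y)-f(\mathbf u,\mathbf v)$ and $h=1$, we get $f\in\cI^{(1)}_{(n)}$. So $\DR_n$ maps onto $\DR^{(1)}_{(n)}$, and both have characteristic $\nabla e_n$.\qed

\subsection{Proof of Theorem~\ref{thmbasis} and Corollary~\ref{corII}}
The multiplicity space of each irreducible representation of the outer $\Sn$ is a direct summand of $\oG_r$. The $M_\nu$ are indecomposable. So, by the Krull--Schmidt theorem, each multiplicity space is again a sum of shifts of them. The shifts lie in $\N$, since $\Gamma_r$ is $\N$-graded and $M_\nu$ is nonzero in degree $0$. Thus
\[
\oG_r\cong\bigoplus_\nu N_{\nu}\otimes M_\nu
\]
for some $\N^2$-graded representations $N_\nu$ of the outer $\Sn$. By Proposition~\ref{propchar}, $\nabla^rf=\sum_\nu(M_\nu,f)\Frob N_\nu$ for every $f$ of degree $n$. By \eqref{eqexpand}, we have $(M_\nu,\Phi_\kappa)=\delta_{\nu\kappa}$. Hence $\nabla^r\Phi_\nu=\Frob N_\nu$. This is a polynomial by \eqref{eqPhi} and Theorem~\ref{thmring}, because $\DR_\mu^{(r)}$ is a finitely generated $\DR_n$-module. So it is Schur positive.

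Part (1) follows from Corollary~\ref{corM} and the surjectivity in Proposition~\ref{proptilt}(2).

For part (2), we have $\Frob\wtR_\kappa=\wtH_\kappa[X;0,t]/b_\kappa(t)$. So \eqref{eqorth} gives
\[
\bigl(M_\nu,\,(-1)^{n-\ell(\mu)}\wtH_\mu[X;0,t]\bigr)=t^{c(\mu)}[M_\nu:\wtR_\mu].
\]
Now use Theorem~\ref{thmM} and \eqref{eqexpand}. The coefficients lie in $\N[t]$ by \eqref{eqdeg}, because $c(\mu)=\sum_i\bigl((\mu_i')^2-\binom{m_i(\mu)+1}2\bigr)\geq0$.

For part (3), equation \eqref{eqeuler} and Proposition~\ref{propspecht} give
\[
(M_\nu,s_{\lambda'})=(-1)^{\iota(\lambda)}\dim_t\tor_{\iota(\lambda)}(M_\nu,V_\lambda).
\]
Corollary~\ref{corII} follows by subtracting the expansions in (2) and using (1).\qed

\subsection{Proof of Theorem~\ref{thmtor}}
Since $\y$ is regular on $\Gamma_r$, we have $\Tor_i^S(\Gamma_r,N)^{\Sn}=\tor_i(\oG_r,N)$ for every module $N$, with $\y$ acting on $N$ by zero. Take $N=V_\lambda$ and $N=R_\mu\otimes\sgn$. The vanishing follows from Propositions~\ref{propspecht} and~\ref{proptilt}(3), and the characters from Proposition~\ref{propchar}.\qed

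\begin{remark}
Theorem~\ref{thmbasis} contains every positivity statement that comes from a vanishing theorem of this kind. Indeed, suppose that $N$ is finite-dimensional and that, for one value of $r$, the group $\tor_i(\oG_r,N)$ is nonzero for a single $i$. Every $M_\nu$ occurs in $\oG_r$, because $\nabla^r\Phi_\nu\neq0$. So \eqref{eqeuler} and \eqref{eqexpand} show that $(-1)^i\omega\Frob N$ expands positively in the $\Phi_\nu$.
\end{remark}

\subsection{Examples}
Let $\mu=(2,1)$ and $r=1$. The polynomials
\[
(x_1-u_1)(y_1-v_2)(x_1-u_3)\qquad\text{and}\qquad(x_1-u_1)(y_1-v_2)(y_1-v_3)
\]
lie in $\mathcal V_1$. Taking $h=x_1-x_2$, we find that $x_1y_1$ and $y_1^2$ lie in $\cI_\mu^{(1)}$. Comparing dimensions gives $\DR^{(1)}_{(2,1)}=\DR_3/(x_iy_i,\,y_i^2:1\leq i\leq3)$. This ring has characteristic
\[
s_3+(q+t+t^2)s_{21}+(qt+t^3)s_{111}=\nabla\omega\wtH_{21}[X;0,t^{-1}].
\]

Now let $n=4$. The only pair of distinct partitions of equal length is $22\lhd31$. The orbit $O_{22}$ is open in the smooth variety $\oC_2$, so $Q_{22,31}=1$. Theorem~\ref{thmbasis}(2) gives
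\[
\Phi_4=-t^{-3}s_4,\qquad\Phi_{31}=-t^{-2}s_{22},\qquad\Phi_{22}=t^{-5}\wtH_{22}[X;0,t],\qquad\Phi_{211}=-t^{-6}\wtH_{211}[X;0,t].
\]
The two highest covers in dominance order expand as
\begin{align*}
\omega\wtH_{4}[X;0,t^{-1}]-\omega\wtH_{31}[X;0,t^{-1}]&=\Phi_4+t\,\Phi_{31}+(t+t^2)\Phi_{22}+t^2\Phi_{211},\\
\omega\wtH_{31}[X;0,t^{-1}]-\omega\wtH_{22}[X;0,t^{-1}]&=\Phi_{31}.
\end{align*}
Theorem~\ref{thmold} says that $\nabla^r$ of each line is Schur positive. Theorem~\ref{thmbasis} says this of each summand. For instance, $\nabla^r$ of the first line minus $t$ times the second is still Schur positive.

\end{document}
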